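\documentclass[11pt,a4paper]{amsart}
\usepackage{mathrsfs,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Eigenfunctions of polyhedra]{Effective equidistribution of eigenfunctions in every polygon and polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any polyhedron in any dimension, almost all members of any orthonormal basis of Dirichlet eigenfunctions become uniformly distributed in position. No condition on the angles is needed. The quantum variance up to energy $E$ is $O((\log E)^{-1/4})$, and for rational polygons it decays like a power of $E$. We also determine exactly which polyhedra have an ergodic billiard flow.
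\end{abstract}

\maketitle

\section{Introduction}

Does a typical high-energy eigenfunction spread its mass evenly over the domain? In a disc it does not. In this note we show that it does whenever the boundary is piecewise flat, and that this happens at an explicit rate.

By a \emph{polyhedron} $D\subset\R^d$, $d\geq2$, we mean a connected open set which is the interior of a finite union of closed $d$-simplices. It need not be convex or simply connected. For $d=2$ we speak of a polygon. Let $0<E_1<E_2\leq\cdots$ be the eigenvalues of $-\Delta$ on $D$ with Dirichlet boundary conditions, and put $N(E)=\#\{n:E_n\leq E\}$. Let $\Gamma\subset O(d)$ be the group generated by the linear parts of the reflections in the faces of $D$. A polygon is \emph{rational} if $\Gamma$ is finite.

Marklof and Rudnick \cite{MR} proved that almost all eigenfunctions of a rational polygon are uniformly distributed in configuration space. We remove the hypotheses on both the angles and the dimension.

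\begin{theorem}\label{main}
Let $D\subset\R^d$ be any polyhedron and $\{\psi_n\}$ any orthonormal basis of Dirichlet eigenfunctions. There is a sequence $n_j\in\N$ of density one along which
\begin{equation}
\int_A|\psi_{n_j}(x)|^2\,dx\longrightarrow\frac{\vol(A)}{\vol(D)}
\end{equation}
for every $A\subset D$ whose boundary is a null set.
\end{theorem}

Here density one means that $\#\{j:n_j\leq N\}\sim N$. Theorem~\ref{main} follows from a bound on the quantum variance. For a Lipschitz function $a$ on $\overline D$, let $\overline a$ be its mean and $\|a\|_{\Lip}$ the sum of its supremum norm and its Lipschitz constant. Set
\[
V(a,E)=\frac1{N(E)}\sum_{E_n\leq E}\Big|\int_Da\,|\psi_n|^2\,dx-\overline a\Big|^2 .
\]

\begin{theorem}\label{rate}
For every polyhedron $D$ there is a constant $C$ such that, for every orthonormal eigenbasis, every Lipschitz $a$ and all $E\geq\max(E_1,2)$,
\begin{equation}\label{lograte}
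V(a,E)\leq C\,\|a\|_{\Lip}^2\,(\log E)^{-1/4}.
\end{equation}
If $D$ is a rational polygon, there is also $\kappa=\kappa(D)>0$ such that
\begin{equation}\label{powerrate}
V(a,E)\leq C\,\|a\|_{\Lip}^2\,E^{-\kappa}.
\end{equation}
\end{theorem}

The same method identifies all invariant functions of the billiard flow on $S^*D=D\times S^{d-1}$.

\begin{theorem}\label{ergodic}
Let $D$ be any polyhedron. A function $f\in L^2(S^*D)$ is invariant under the billiard flow if and only if $f(x,\omega)=f_0(\omega)$ almost everywhere, with $f_0$ invariant under $\Gamma$. The flow is ergodic if and only if $\Gamma$ is infinite and acts irreducibly on $\R^d$.
\end{theorem}

Zelditch and Zworski \cite{ZZ} showed that, in a domain with piecewise smooth Lipschitz boundary and ergodic billiard flow, a density-one sequence of eigenfunctions is uniformly distributed in phase space. We therefore obtain:

\begin{corollary}
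Suppose that $\partial D$ is Lipschitz and $\Gamma$ is infinite and irreducible, as is the case for every simple polygon with an angle outside $\pi\mathbb Q$. Then there is a density-one sequence along which $\langle A\psi_n,\psi_n\rangle$ tends to the Liouville average of the principal symbol of $A$, for every classical pseudo-differential operator $A$ of order zero whose kernel has compact support in $D\times D$.
\end{corollary}

The proof in \cite{MR} rests on the theorem of Kerckhoff, Masur and Smillie \cite{KMS} on directional flows, and gives no rate. Hippi and Mikkelsen \cite{HM} recently studied quantum mixing in the same rational setting. By \cite{ZZ}, the conclusion of Theorem~\ref{main} also holds for the polygons known to be ergodic. These include a dense $G_\delta$ set \cite{KMS} and Vorobets' very well approximable polygons \cite{Vorobets}. The closest earlier work is a pair of 2026 preprints of OpenAI \cite{OA1,OA2}, which build on the framework of Forni and Moll \cite{FM}. They prove ergodicity, weak mixing and quantum ergodicity for every triangle with an irrational angle. Their analytic argument uses little that is special to triangles, but it is two-dimensional, and it passes through two successive weak limits which yield no rate. Rates for the quantum variance were known in negative curvature, where Zelditch \cite{Zelditch} obtained $O(1/\log E)$, and on the standard flat torus, where Hezari and Rivi\`ere \cite{HR} obtained a power saving. We know of no earlier rate for a non-integrable polygon.

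We take two ideas from \cite{OA1,OA2}. One is to average over long thin tubes that avoid the singularities. The other is to pair a tail of the angular Fourier series with a mixed derivative $XYu$, where $X$ differentiates along the flow and $Y$ across it; Lemma~\ref{energy} expresses this pairing as an inequality. The main new point is that the mixed derivatives coming from tubes of different dyadic lengths are almost orthogonal (Lemma~\ref{approx}). Averaging over the lengths then replaces both weak limits by an estimate. Working on the bundle of $2$-frames makes the argument independent of the dimension. This is carried out in \S\ref{sec:averages}. In \S\ref{sec:proof} we pass to eigenfunctions by a wave packet argument which remains valid for times as large as a power of $E$.

\subsection*{Remarks}

\begin{enumerate}
\item A subsequence is needed in Theorem~\ref{main}, as the eigenfunctions $\sin x\sin ny$ of a square show.

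\item We do not claim that the exponent $1/4$ is optimal, and we have not been able to decide whether \eqref{powerrate} holds for all polyhedra.

\item By \eqref{powerrate}, only $O(E^{1-\kappa})$ eigenfunctions of a rational polygon with $E_n\leq E$ can have a fixed excess of mass in a given open region. This limits the extent to which the superscars of Bogomolny and Schmit \cite{BS} can be seen in position.

\item Theorem~\ref{rate} implies that almost all eigenfunctions equidistribute in all balls of radius $(\log E_n)^{-\beta}$, and for rational polygons in all balls of radius $E_n^{-\beta}$, for some $\beta>0$. See the end of \S\ref{sec:proof}.

\item For a simplex, $\Gamma$ is irreducible, since any $d$ of the $d+1$ normals are linearly independent. So the billiard in any simplex with a dihedral angle outside $\pi\mathbb Q$ is ergodic. An example is the motion, at fixed energy, of $d\geq2$ elastic point masses $m_1,\dots,m_d$ in an interval, whenever $\arctan\sqrt{m_1/m_2}\notin\pi\mathbb Q$.
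\end{enumerate}

\section{Background on billiards in polyhedra}\label{sec:background}

Throughout, $C$ and $c$ denote positive constants depending only on $D$ and on fixed cutoff functions. Norms without a subscript are $L^2$ norms.

Let $H_1,\dots,H_m$ be the distinct hyperplanes spanned by the facets of the simplices that make up $\overline D$. Let $\delta(x)$ be the second smallest of the numbers $\dist(x,H_i)$, counted with multiplicity. The function $\delta$ is $1$-Lipschitz, and its zero set $\Sigma$ is a finite union of affine subspaces of codimension two. Glue two copies of $\overline D\setminus\Sigma$ along $\partial D\setminus\Sigma$. The result is a connected flat manifold $M$ without boundary, to which we lift all functions on $\overline D$. The sets $\{\delta\geq w\}\subset M$, $w>0$, are compact, and
\begin{equation}\label{codim}
\vol\{x\in M:\delta(x)\leq w\}\leq Cw^2 .
\end{equation}
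The open ball in $\R^d$ of radius $\delta(x)$ about $x$ meets at most one $H_i$. Hence the ball of that radius about $x$ in $M$ is an embedded Euclidean ball.

The $H_i$ cut $M$ into finitely many convex cells, and any two cells are joined by a chain of cells with common facets. The Poincar\'e and trace inequalities on the cells therefore give
\begin{equation}\label{poincare}
\|b-\overline b\|\leq C\|\nabla b\|\qquad(b\in C_c^\infty(M)).
\end{equation}

We identify vectors with covectors, and write $z=(x,\omega)$ for points of $S^*M$. Let $\mu$ be the Liouville probability measure and $\Phi^t$ the geodesic flow, which preserves $\mu$ where it is defined. Folding $M$ onto $\overline D$ takes $\Phi^t$ to the billiard flow and $\mu$ to the Liouville measure on $S^*D$. Consider the open sets
\[
U(T,w)=\{z:\ \Phi^tz\text{ is defined and }\delta(\Phi^tz)>w\text{ for all }|t|\leq T\}.
\]
A geodesic can only cease to exist if $\delta\to0$ along it. So if $z\notin U(T,w)$, there is an integer $j$ with $|j|\leq T/w$ for which $\Phi^{jw}z$ is defined and $\delta(\Phi^{jw}z)\leq2w$. By \eqref{codim},
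\begin{equation}\label{tubes}
\mu\big(S^*M\setminus U(T,w)\big)\leq CTw\qquad(0<w\leq T).
\end{equation}
In particular almost every geodesic is defined for all time.

Fix an even function $\varrho\in C_c^\infty(-1,1)$ with $\varrho\geq0$, $\int\varrho=1$ and $\widehat\varrho\geq0$, where $\widehat\varrho(\tau)=\int\varrho(t)\e^{\ii t\tau}dt$. Then $\widehat\varrho\leq1$, and $\widehat\varrho\geq1/2$ on $[-1,1]$. The sharp and the smooth time averages of an observable $a$ are
\[
a^T=\frac1{2T}\int_{-T}^Ta\circ\Phi^t\,dt,\qquad
K_Ta=\frac1T\int\varrho(t/T)\,a\circ\Phi^t\,dt .
\]
In the spectral representation of the flow they multiply $a$ by $\sin(T\tau)/(T\tau)$ and by $\widehat\varrho(T\tau)$ respectively.

Let $Z$ be the bundle of orthonormal pairs $(x,\omega,\omega')$ over $M$, with its natural probability measure. We regard functions on $S^*M$ as functions on $Z$ that do not depend on $\omega'$. In flat coordinates put
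\[
X=\omega\cdot\nabla_x,\qquad Y=\omega'\cdot\nabla_x .
\]
These are globally defined commuting vector fields on $Z$. For a function or distribution $u$ on $S^*M$ we have
\begin{equation}\label{gradient}
\nabla_xu=\omega\,Xu+(d-1)\int\omega'\,Yu\;d\omega',
\end{equation}
where $d\omega'$ is the uniform probability measure on the unit vectors orthogonal to $\omega$. The rotations
\[
R_\theta(x,\omega,\omega')=(x,\ \omega\cos\theta+\omega'\sin\theta,\ \omega'\cos\theta-\omega\sin\theta)
\]
preserve the measure on $Z$. The operators
\[
P_ku=\frac1{2\pi}\int_0^{2\pi}\e^{-\ii k\theta}\,u\circ R_\theta\,d\theta\qquad(k\in\Z)
\]
are mutually orthogonal projections of $L^2(Z)$ whose sum is the identity.

Finally, let $\mathscr S$ be the space of bounded, measurable, compactly supported functions on $Z$ which, in flat coordinates, are smooth in $x$ with each $x$-derivative bounded. No regularity in $(\omega,\omega')$ is required. The operators $X$, $Y$ and $P_k$ preserve $\mathscr S$. A partition of unity on $M$ shows that $X$ and $Y$ are skew-symmetric on $\mathscr S$.

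\section{Decay of time averages}\label{sec:averages}

\begin{lemma}\label{energy}
For $u\in\mathscr S$ and $k\in\Z$,
\[
\|P_kYu\|^2\leq\|Xu\|^2+2\|u\|\,\|XYu\| .
\]
\end{lemma}

\begin{proof}
We use the raising and lowering operators $\eta_\pm=X\mp\ii Y$, as in \cite{GK,FM}. They satisfy
\[
\eta_\pm^*=-\eta_\mp,\qquad \eta_\pm P_k=P_{k\pm1}\eta_\pm,\qquad \eta_+^2-\eta_-^2=-4\ii XY .
\]
The second identity holds because $R_\theta$ multiplies $\omega\mp\ii\omega'$ by $\e^{\pm\ii\theta}$. Put
\[
q_k=\Re\langle P_k\eta_+u,P_k\eta_-u\rangle=\|P_kXu\|^2-\|P_kYu\|^2 .
\]
Then
\[
\Re\langle\eta_\pm^2u,P_ku\rangle=-\Re\langle\eta_\pm u,P_{k\mp1}\eta_\mp u\rangle=-q_{k\mp1}.
\]
Subtracting these two identities gives $q_{k+1}-q_{k-1}=\Re\langle-4\ii P_kXYu,P_ku\rangle$. By Cauchy--Schwarz,
\[
\sum_{k\in\Z}|q_{k+1}-q_{k-1}|\leq4\|XYu\|\,\|u\| .
\]
Since $q_k\to0$ both as $k\to\infty$ and as $k\to-\infty$, the left side is at least $2|q_k|$ for each $k$.
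\end{proof}

The next lemma approximates time averages by functions for which the right side in Lemma~\ref{energy} is small.

\begin{lemma}\label{approx}
Let $a$ be a continuous real function on $S^*M$ with $|a|\leq1$, which in flat coordinates is locally $1$-Lipschitz in $x$. For $J\in\N$ put
\[
b_J=\frac1J\sum_{j=1}^JK_{2^j}a .
\]
For every $0<\epsilon\leq1$ there is a real function $u\in\mathscr S$, independent of $\omega'$, with $|u|\leq1$ and
\begin{equation}\label{approxeq}
\|u-b_J\|_{L^1}\leq C_1\epsilon,\qquad\|Xu\|\leq\frac CJ,\qquad\|XYu\|^2\leq\frac C{\epsilon J}.
\end{equation}
Here $C_1\geq1$ is a constant.
\end{lemma}

\begin{proof}
We first treat a single scale. Let $0<w\leq1\leq T$ and write $U_l=U(lT,lw)$. If $z=(x,\omega)\in U_1$, the Euclidean balls along the geodesic of $z$ fit together, so that $\exp_x$ is defined and is a local isometry near the convex tube
\[
Q_\omega=\{t\omega+y:\ |t|\leq T,\ |y|\leq w\}.
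\]
For $y\in Q_\omega$ let $z+y\in S^*M$ be the parallel transport of $z$ along the segment from $x$ to $\exp_xy$. After a time shift of at most $T$, the geodesics of $z$ and $z+y$ run parallel at distance at most $w$. Hence, for $l\geq1$,
\begin{equation}\label{nested}
\text{if one of $z$, $z+y$ lies in $U_{l+1}$, the other lies in $U_l$.}
\end{equation}

Let $\phi\geq0$ be smooth, radial, of integral one and supported in the unit ball of $\R^d$. The kernel
\[
G_\omega(y)=\frac1{Tw^d}\int\varrho(t/T)\,\phi\Big(\frac{y-t\omega}w\Big)\,dt
\]
is a probability density supported in $Q_\omega$. Define
\[
u_{T,w}(z)=\int G_\omega(y)\,(a\mathbf 1_{U_3})(z+y)\,dy\qquad(z\in U_1).
\]
By \eqref{nested} this vanishes outside $U_2$, whose closure is a compact subset of $U_1$. We extend it by zero. For fixed $\omega$ it is locally a convolution in $x$, so we may put all derivatives on the kernel. Thus $u_{T,w}\in\mathscr S$, $|u_{T,w}|\leq1$, and
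\begin{equation}\label{supbounds}
|Xu_{T,w}|\leq CT^{-1},\qquad|X^2u_{T,w}|\leq CT^{-2},\qquad|Y^2u_{T,w}|\leq Cw^{-2}.
\end{equation}
On the open set $U_4$ the factor $\mathbf 1_{U_3}$ may be dropped, again by \eqref{nested}. There we have $|u_{T,w}-K_Ta|\leq w$. We also have $|Y^2u_{T,w}|\leq Cw^{-1}$ there, because one derivative can be put on $a$. The complement of $U_4$ has measure at most $CTw$ by \eqref{tubes}. Therefore
\begin{equation}\label{L1bounds}
\|u_{T,w}-K_Ta\|_{L^1}\leq CTw,\qquad\|Y^2u_{T,w}\|_{L^1}\leq CT/w .
\end{equation}

Now let $u_j$ be the function $u_{T,w}$ with $T=2^j$ and $w=\epsilon2^{-j}$, and put $u=J^{-1}\sum_{j=1}^Ju_j$. The first two bounds in \eqref{approxeq} follow from \eqref{L1bounds} and \eqref{supbounds}. For $i\leq j$, two integrations by parts give
\[
|\langle XYu_i,XYu_j\rangle|=|\langle Y^2u_i,X^2u_j\rangle|
\leq\|Y^2u_i\|_{L^1}\|X^2u_j\|_{L^\infty}\leq C\epsilon^{-1}4^{i-j}.
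\]
Summing over $i$ and $j$ proves the third bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ergodic}]
Let $\Pi$ be the orthogonal projection of $L^2(S^*M)$ onto the invariant functions. Let $a$ be as in Lemma~\ref{approx} and $f=\Pi a$. By the spectral theorem, $b_J\to f$ in $L^2$. Let $u^{(J)}$ be given by Lemma~\ref{approx} with $\epsilon=J^{-1/2}$. Then $u^{(J)}\to f$, $Xu^{(J)}\to0$ and $XYu^{(J)}\to0$ in $L^2$. By Lemma~\ref{energy}, $P_kYu^{(J)}\to0$ for each $k$. So for $\varphi\in C_c^\infty(Z)$,
\[
\langle f,YP_k\varphi\rangle=-\lim_{J\to\infty}\langle P_kYu^{(J)},\varphi\rangle=0 .
\]
The series $\sum_kP_k\varphi$ converges to $\varphi$ in $C^1$, so $Yf=0$ as a distribution. Also $Xf=0$, and \eqref{gradient} gives $\nabla_xf=0$. The admissible $a$ span a dense subspace of $L^2(S^*M)$. Hence every invariant function satisfies $\nabla_xf=0$.

Apply this to the lift of an invariant function of the billiard. As $D\setminus\Sigma$ is connected, $f(x,\omega)=f_0(\omega)$ on $S^*D$. In a chart of $M$ across a face with linear reflection $\gamma$, the lift equals $f_0(\omega)$ on one side and $f_0(\gamma\omega)$ on the other. So $f_0$ is $\Gamma$-invariant. Conversely, every such $f_0$ is clearly preserved by the flow.

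If $\Gamma$ is finite or reducible, there are non-constant $\Gamma$-invariant functions on $S^{d-1}$. Otherwise we use the theorem of Eaton and Perlman \cite{EP}: if the closed subgroup of $O(d)$ generated by a set of reflections is infinite and irreducible, it equals $O(d)$. Since $O(d)$ acts continuously on $L^2(S^{d-1})$, it follows that $f_0$ is constant.
\end{proof}

For observables that depend only on position, the argument gives a rate.

\begin{proposition}\label{logdecay}
For every polyhedron $D$, every Lipschitz function $a$ on $\overline D$ and all $T\geq2$,
\[
\int|a^T-\overline a|^2\,d\mu\leq C\|a\|_{\Lip}^2(\log T)^{-1/4}.
\]
\end{proposition}

\begin{proof}
We may assume that
\begin{equation}\label{normal}
a\text{ is real},\qquad\overline a=0,\qquad\|a\|_{\Lip}\leq1 .
\end{equation}
Put $s=\langle b_J,a\rangle$. The spectral multiplier that takes $a$ to $b_J$ has values in $[0,1]$, so $\|b_J\|^2\leq s\leq1$. We claim that $s\leq CJ^{-1/4}$.

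Suppose $s>0$ and take $u$ from Lemma~\ref{approx} with $\epsilon=s/(2C_1)$. Then $\|u-b_J\|_{L^1}\leq s/2$ and $|u-b_J|\leq2$. Hence
\[
\langle u,a\rangle\geq s/2,\qquad\|u\|\leq2\sqrt s .
\]
Lemma~\ref{energy} now gives, for all $k$,
\[
\|P_kYu\|^2\leq CJ^{-2}+C\sqrt s\,(sJ)^{-1/2}\leq CJ^{-1/2}.
\]
Let $\underline u\in C_c^\infty(M)$ be the average of $u$ over directions. We average \eqref{gradient} over $\omega$. The coordinates of $\omega'$ lie in the range of $P_1+P_{-1}$, so only these two modes of $Yu$ contribute. Thus
\[
\|\nabla\underline u\|\leq C\big(\|Xu\|+\|P_1Yu\|+\|P_{-1}Yu\|\big)\leq CJ^{-1/4}.
\]
Since $a$ depends only on $x$ and has mean zero, \eqref{poincare} yields
\[
s/2\leq\langle u,a\rangle=\langle\underline u,a\rangle\leq CJ^{-1/4},
\]
as claimed.

Let $\sigma$ be the spectral measure of $a$. The multiplier of $b_J$ is at least $1/2$ for $|\tau|\leq2^{-J}$, so $\sigma([-2^{-J},2^{-J}])\leq2s\leq CJ^{-1/4}$ for every $J$. Therefore
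\[
\|a^T\|^2=\int\frac{\sin^2T\tau}{T^2\tau^2}\,d\sigma(\tau)\leq\sigma\big([-T^{-1/2},T^{-1/2}]\big)+\frac1T\leq C(\log T)^{-1/4}.\qedhere
\]
\end{proof}

For rational polygons, Athreya and Forni \cite{AF} proved a power saving in almost every direction, with a constant that depends measurably on the direction. We need a bound in mean square. Like theirs, our proof uses the recurrence of Teichm\"uller geodesics.

\begin{proposition}\label{powerdecay}
If $D$ is a rational polygon, there is $\alpha>0$ such that, for every Lipschitz function $a$ on $\overline D$ and all $T\geq1$,
\[
\int|a^T-\overline a|^2\,d\mu\leq C\|a\|_{\Lip}^2T^{-\alpha}.
\]
\end{proposition}

\begin{proof}
Unfold $D$ to a compact connected translation surface $S$ \cite{MT}. By scaling we may assume that $S$ has area one, and we assume \eqref{normal}. It suffices to bound the mean square of $a^T$ for the straight-line flows on $S$, averaged over the direction $\omega\in S^1$. If $S$ is a torus, Fourier expansion gives
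\[
\|a^T\|^2=\sum_{\xi\neq0}|\widehat a(\xi)|^2\int_{S^1}\frac{\sin^2(T\omega\cdot\xi)}{(T\omega\cdot\xi)^2}\,d\omega\leq\frac CT .
\]

Let $S$ have genus at least two. Write $S_{\omega,t}$ for the surface obtained by multiplying lengths in direction $\omega$ by $\e^{-t}$ and perpendicular lengths by $\e^t$. Athreya's large deviation theorem \cite[Theorem~1.1(3)]{Athreya} provides a compact subset of the stratum of $S$ with the following property. Call $t$ \emph{good} for $\omega$ if $S_{\omega,t}$ lies in that subset. Then the set of $\omega$ for which the good times fill less than half of $[0,t]$ has measure at most $C\e^{-ct}$. By compactness there is $\ell>0$ such that, at good times, all saddle connections of $S_{\omega,t}$ have length at least $10\ell$.

At a good time, slit $S_{\omega,t}$ along all segments of length $\ell$ that leave a cone point in direction $\pm\omega$. The slit surface satisfies a Poincar\'e inequality with a uniform constant. To see this, note that the $4\ell$-neighbourhoods of the cone points are disjoint embedded cones. The rays in directions $\pm\omega$ cut them into half-discs. The set of points at distance at least $2\ell$ from the cone points is connected; choose a maximal $(\ell/10)$-separated subset of it. The discs of radius $\ell$ about these points miss the slits. They are embedded, since a closed geodesic shorter than $2\ell$ would lie in a cylinder bounded by saddle connections shorter than $2\ell$. These discs and half-discs are bounded in number and cover the surface up to a null set. Any two of them are joined by a chain with consecutive overlaps of area at least $c$. The Poincar\'e inequalities on the pieces combine along these chains.

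Put $T=\ell\e^t$ and let $f=K_Ta$, for the flow in direction $\omega$. This function has mean zero and is locally Lipschitz on the slit surface. Its gradient there is $(\e^tXf,\e^{-t}Yf)$, and $|Yf|\leq1$. So if $\sigma_\omega$ is the spectral measure of $a$ for this flow, then at good times
\begin{equation}\label{gap}
\int\widehat\varrho(T\tau)^2\,d\sigma_\omega\leq C\int(T\tau)^2\,\widehat\varrho(T\tau)^2\,d\sigma_\omega+CT^{-2}.
\end{equation}
Consider the decreasing function
\[
m_\omega(t)=\int\frac{d\sigma_\omega}{1+T^2\tau^2}+\frac1{T^2},\qquad
-m_\omega'(t)=2\int\frac{T^2\tau^2\,d\sigma_\omega}{(1+T^2\tau^2)^2}+\frac2{T^2}.
\]
For all real $r$ we have
\[
\frac1{1+r^2}\leq4\widehat\varrho(r)^2+\frac{2r^2}{(1+r^2)^2},\qquad r^2\,\widehat\varrho(r)^2\leq\frac{Cr^2}{(1+r^2)^2}.
\]
Hence \eqref{gap} gives $m_\omega'\leq-c\,m_\omega$ at good times. Since $m_\omega(0)\leq C$, the large deviation bound gives $\int m_\omega(t)\,d\omega\leq C\e^{-ct}$. As $r^{-2}\sin^2r\leq2/(1+r^2)$, the mean square of $a^T$ is at most twice this integral.
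\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{rate}}\label{sec:proof}

The following is an effective version of the bound from \cite{ZZ} on which \cite{MR} is based. We prove it using the standard wave packet (Husimi) densities.

\begin{proposition}\label{transfer}
For every polyhedron $D$, every Lipschitz function $a$ on $\overline D$, all $T\geq1$ and all $E\geq\max(E_1,2)$,
\[
V(a,E)\leq C\int|a^T-\overline a|^2\,d\mu+C\|a\|_{\Lip}^2\,TE^{-1/6}.
\]
\end{proposition}

\begin{proof}
Assume \eqref{normal}, and put $\lambda=\sqrt E$ and $w=\lambda^{-1/3}$. All sums are over $E_n\leq E$. Extend $\psi_n/\sqrt2$ to $M$ as an odd function, and call the result $\psi_n$ again. By the reflection principle these are smooth solutions of $-\Delta\psi_n=E_n\psi_n$, and they are orthonormal in $L^2(M)$. The Dirichlet heat kernel at time $1/E$ is dominated by that of $\R^d$, and $D$ contains a cube. Hence
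\begin{equation}\label{weyl}
\sum|\psi_n(x)|^2\leq C\lambda^d,\qquad c\lambda^d\leq N(E)\leq C\lambda^d .
\end{equation}
Put $a_n=\int_Ma|\psi_n|^2dx\in[-1,1]$. It suffices to bound $V=\lambda^{-d}\sum a_n^2$.

Fix a smooth real radial function $\chi$, supported in the unit ball, with $\int\chi^2=1$. Put $g(y)=w^{-d/2}\chi(y/w)$. For $\delta(x)>w$ and $\xi\in T_xM$ define, in flat coordinates,
\[
W_n=W_n[g](x,\xi)=(2\pi)^{-d/2}\int\psi_n(x+y)\,g(y)\,\e^{-\ii\xi\cdot y}\,dy .
\]
We use the same notation with $g$ replaced by one of its derivatives. If $\tilde g$ is $g$ or such a derivative, then Bessel's inequality, Plancherel's theorem and \eqref{weyl} give
\begin{equation}\label{bessel}
\sum|W_n[\tilde g]|^2\leq\|\tilde g\|^2,\qquad\sum\int|W_n[\tilde g]|^2\,d\xi\leq C\lambda^d\|\tilde g\|^2 .
\end{equation}
Integration by parts and the eigenvalue equation give $\nabla_xW_n=\ii\xi W_n-W_n[\nabla g]$ and
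\begin{equation}\label{helmholtz}
(|\xi|^2-E_n)W_n=W_n[\Delta g]-2\ii\,\xi\cdot W_n[\nabla g].
\end{equation}
Multiplying \eqref{helmholtz} by $\overline{W_n}$ and taking imaginary parts, we find
\begin{equation}\label{transport}
\xi\cdot\nabla_x|W_n|^2=-\Im\big(\overline{W_n}\,W_n[\Delta g]\big).
\end{equation}

Define $h_n\geq0$ on $S^*M$ by
\[
h_n(x,\omega)=\vol(M)\,\vol(S^{d-1})\int_0^{2\lambda}|W_n(x,r\omega)|^2\,r^{d-1}\,dr
\]
if $\delta(x)>w$, and by $h_n=0$ otherwise. We have $\|\Delta g\|\leq Cw^{-2}$ and $d\geq2$. So \eqref{bessel} and \eqref{transport} show that, over $\{\delta>w\}$,
\begin{equation}\label{husimi}
\sum h_n\leq C\lambda^d,\qquad\sum|Xh_n|\leq C\lambda^{d-1}w^{-2}=C\lambda^dw .
\end{equation}

Next we compare $\int ah_n\,d\mu$ with $a_n$. For $|\xi|>2\lambda$, \eqref{helmholtz} gives
\[
|W_n|\leq C\lambda^{-2}|W_n[\Delta g]|+C\lambda^{-1}|W_n[\nabla g]| .
\]
By \eqref{bessel}, therefore,
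\[
\sum\int_{|\xi|>2\lambda}|W_n|^2\,d\xi\leq C\lambda^d(\lambda w)^{-2}\leq C\lambda^dw .
\]
Regarding $g$ as a function of the radius, we also have, by Plancherel's theorem,
\begin{gather*}
\int_{\delta(x)>w}\int a(x)|W_n(x,\xi)|^2\,d\xi\,dx=\int_M\tilde a\,|\psi_n|^2\,dx',\\
\tilde a(x')=\int_{\delta(x)>w}a(x)\,g(\dist(x,x'))^2\,dx .
\end{gather*}
A ball of radius $w$ in $M$ has at most twice the Euclidean volume, so $|\tilde a|\leq C$. The same computation with $1$ in place of $a$ shows that $\int h_n\,d\mu\leq C$. Where $\delta>2w$ we have $|\tilde a-a|\leq w$. Together with \eqref{codim} and \eqref{weyl}, these bounds give
\begin{equation}\label{marginal}
\sum\Big|a_n-\int ah_n\,d\mu\Big|\leq C\lambda^dw .
\end{equation}

Now let $F=\lambda^{-d}\sum a_nh_n$. By \eqref{husimi} we have $|F|\leq C$ everywhere and $|F^T-F|\leq CTw$ on $U(T,w)$. Hence $\|F^T-F\|_{L^1}\leq CTw$ by \eqref{tubes}. Using \eqref{marginal} and the symmetry of time averaging, we obtain
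\[
V\leq\langle F,a\rangle+Cw\leq\langle F^T,a\rangle+CTw\leq\|F\|\,\|a^T\|+CTw .
\]
By Cauchy--Schwarz and \eqref{husimi},
\[
\|F\|^2\leq\lambda^{-2d}\int\Big(\sum a_n^2h_n\Big)\Big(\sum h_n\Big)\,d\mu\leq CV .
\]
It follows that $V\leq C\|a^T\|^2+CTw$, and $w=E^{-1/6}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
Take $T=2E^{1/12}$ in Proposition~\ref{transfer}. Then Proposition~\ref{logdecay} gives \eqref{lograte}, and Proposition~\ref{powerdecay} gives \eqref{powerrate} with $\kappa=\min(\alpha,1)/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varepsilon(E)$ denote $(\log E)^{-1/4}$, or $E^{-\kappa}$ if $D$ is a rational polygon. Put
\[
\mathscr D_n=\sup_{\|a\|_{\Lip}\leq1}\Big|\int_Da\,|\psi_n|^2\,dx-\overline a\Big| .
\]
For $0<s\leq1$ take a partition of unity on $\overline D$ by $O(s^{-d})$ functions, with supports of diameter at most $s$ and Lipschitz norms $O(1/s)$. Every $a$ with $\|a\|_{\Lip}\leq1$ is uniformly within $s$ of a combination of these functions with coefficients bounded by one. Apply Theorem~\ref{rate} to each of them, and choose $s=\varepsilon(E)^{1/(2d+4)}$. For large $E$ this gives
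\[
\frac1{N(E)}\sum_{E_n\leq E}\mathscr D_n\leq Cs+Cs^{-d-1}\varepsilon(E)^{1/2}\leq C\varepsilon(E)^{1/(2d+4)} .
\]
By Markov's inequality on dyadic energy ranges, together with \eqref{weyl},
\begin{equation}\label{discrepancy}
\mathscr D_n\leq\varepsilon(E_n)^{1/(2d+5)}
\end{equation}
for all $n$ in a set of density one. Along this set the measures $|\psi_n|^2dx$ converge weakly on $\overline D$ to normalized Lebesgue measure. The portmanteau theorem completes the proof.
\end{proof}

To justify Remark~(iv), approximate the indicator of a ball from above and below by Lipschitz functions. This shows that $\int_B|\psi_n|^2dx\sim\vol(B)/\vol(D)$, uniformly over balls $B\subset D$ of radius $r_n$, provided that $\mathscr D_n=o(r_n^{d+1})$. By \eqref{discrepancy}, along a sequence of density one we may take $r_n$ to be a small positive power of $\varepsilon(E_n)$.

\end{document}
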